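\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\LL{\mathbb L}
\def\HH{\mathbb H}
\def\JJ{\mathbb J}
\def\PP{\mathbb P}
\def\Y{\mathcal Y}
\def\OO{\mathcal O}
\def\K{\mathcal K}
\def\V{\mathcal V}
\def\W{\mathcal W}
\def\C{\mathcal C}
\def\DD{\mathcal D}
\def\one{\mathbf 1}
\def\e{\varepsilon}
\def\RG{R\Gamma}
\def\RHom{R\mathrm{Hom}}
\def\Tr{\mathrm{Tr}}
\def\EM{\mathrm{EM}}
\def\Sym{\mathrm{Sym}}
\def\Pic{\mathrm{Pic}}
\def\Ext{\mathrm{Ext}}

\begin{document}

\title{Invertible $E(n)$-local spectra and a gap\\ in the monochromatic layers}
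\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for $p>n+1$ every invertible $E(n)$-local spectrum is a suspension of the $E(n)$-local sphere, and that $E(n)$-localization does not change the first $2p(p-1)-n^2-n$ stable stems. Both results come from a vanishing theorem for the cohomology of the Morava stabilizer groups. It is obtained by comparing the Morava $E$-theories of all heights up to $n$ on the stack of displays.
\end{abstract}

\section{Introduction}

Fix a prime $p$, and let $\mathcal S_n$ be the category of $E(n)$-local spectra. The $p$-local sphere $S$ is the limit of its localizations $L_nS$. The monochromatic layer $M_nS$, the fibre of $L_nS\to L_{n-1}S$, is governed by the Morava $E$-theory $E_n$ with its action of the extended stabilizer group $G_n$. Torii \cite{Torii} showed that, for a finite spectrum, these data at height $n+1$ determine the data at height $n$. His theorem concerns invariants. The way in which the layers fit together depends on the higher cohomology of $G_n$, and for $n\ge3$ little of it is known in nonzero internal degrees. In particular the layers are not connective, and chromatic convergence does not say which stems a given layer affects.

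The Picard group of $\mathcal S_n$ is a basic test case. Hovey and Sadofsky \cite{HS} proved that $\Pic(\mathcal S_n)\cong\Z$ if $2p-2>n^2+n$; see also \cite{Heard}. In that range the obstruction groups lie above the cohomological dimension. For $p=n+1$ the conclusion can fail: there are exotic invertible spectra for $(n,p)=(1,2)$ and $(2,3)$ \cite{HS,GHMR}. Between the linear and the quadratic bound one has to compute the obstruction groups (cf.\ \cite{KamiyaShimomura}), and as far as we know the problem has been open there, starting with $(n,p)=(3,5)$. Our main theorem settles this whole range.

\begin{theoremA}[Theorem~\ref{thm:A}]
Let $n\ge1$ and $p>n+1$.
\begin{enumerate}
\item Every invertible object of $\mathcal S_n$ is a suspension of $L_nS$. Thus $\Pic(\mathcal S_n)\cong\Z$.
\item The map $\pi_iS\to\pi_iL_nS$ is an isomorphism for $0\le i<2p(p-1)-n^2-n$.
\end{enumerate}
\end{theoremA}

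It follows from a gap in the algebraic monochromatic layers, which holds in all cohomological degrees.

\begin{theoremB}[Theorem~\ref{thm:B}]
Let $n\ge2$ and $p>n+1$. For $0<t<2p(p-1)$,
\[ H^*\bigl(G_n;(E_n)_t/(p^\infty,u_1^\infty,\ldots,u_{n-1}^\infty)\bigr)=0. \]
\end{theoremB}

The $K(n)$-local Picard group was computed for $p>(n^2+1)/2$ in \cite{BSSW}, and its first obstruction group was studied in \cite{CZ}. The localizations $L_{n-1}L_{K(n)}S$ are studied in \cite{BMR,OAI}. We use none of these results.

Instead we place the Lubin--Tate spaces of all heights $m\le n$ on one stack $\Y$, the stack of Zink's displays of height $n$ and dimension one. Displays were brought into homotopy theory by Lawson \cite{Lawson}. The layer of height $m$ occurs in the local cohomology of $\Y$ along its $m$th stratum, so Theorem~B says that in small positive weights the ordinary stratum carries all the cohomology of $\Y$. That cohomology is the trace of a functor on representations of $GL_n$ of the Witt vectors. The functor divides weights by $p$, and this makes its trace computable. The idea of such a contraction goes back to the study of finite groups of Lie type through the Lang map (cf.\ \cite{BNP}), and our use of an Eilenberg--Moore construction is modelled on \cite{Quillen}. The operator in Lemma~\ref{lem:periodic} is the analogue of the operator $U_p$, which lowers the weight of modular forms mod $p$.

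The paper is arranged as follows. In \S\ref{sec:witt} we collect facts on groups of Witt vectors, and in \S\ref{sec:displays} we describe $\Y$ and its strata. In \S\ref{sec:traces} we prove the trace formula and use it to compare different heights. In \S\ref{sec:lie} we compute the cohomology of $G_n$ with coefficients in one character. In \S\ref{sec:weights} we compute the cohomology of $\Y$ in small weights, and in \S\ref{sec:ordinary} we restrict it to the ordinary stratum and prove Theorem~B. In \S\ref{sec:main} we prove Theorem~A.

\section{Groups of Witt vectors}\label{sec:witt}

From now on $p>n+1$, and schemes are over $\F_p$. Let $W$ be the ring scheme of Witt vectors, with Frobenius $F$ and Verschiebung $V$, and let $W[F]$ be the kernel of $F$. Put $\LL=GL_n(W)$. A superscript $(m)$ denotes the corresponding object for $GL_m$.

Let $D$ be the standard representation of $GL_n$, with basis $e_1,\ldots,e_n$, and put $D_j=\langle e_1,\ldots,e_j\rangle$. The diagonal torus $T$ lies in $\LL$ by the Teichm\"uller map. A weight $\lambda=\sum\lambda_i\e_i$ has \emph{coordinates} $\lambda_i$ and \emph{degree} $\sum\lambda_i$.

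For an affine group scheme $G$, let $\DD(G)$ be the bounded derived $\infty$-category of finite-dimensional representations, with unit $\one$. For a homomorphism $f$, the functor $f_*$ is the derived right adjoint of $f^*$. It takes the cohomology of $\ker f$ and then applies derived induction. The weights of a complex are those of its cohomology. An object is \emph{built from} others if it lies in the thick subcategory which they generate. For a vector space $\mathfrak v$ we write $\mathfrak v^\sharp=\mathfrak v\otimes W[F]$. If $\mathfrak q$ is a subalgebra of the matrix algebra, possibly without unit, spanned by matrix units $E_{ij}$, we regard $\mathfrak q^\sharp$ as the subgroup $1+\mathfrak q\otimes W[F]$ of $\LL$.

\begin{lemma}\label{lem:pd}
The cohomology $\RG(\mathfrak q^\sharp,X)$ is computed by the Chevalley--Eilenberg complex $\Lambda^*\mathfrak q^\vee\otimes X$, compatibly with $T$. For the additive group $\mathfrak v^\sharp$ we have $H^j(\mathfrak v^\sharp,\one)=\Lambda^j\mathfrak v^\vee$.
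\end{lemma}

\begin{proof}
The group $W[F]$ is the divided power hull of the origin in $\mathbb G_a$ \cite[\S3.2]{Drinfeld}. Hence $\mathfrak q^\sharp$ is the divided power hull of the identity in a smooth group with Lie algebra $\mathfrak q$. By the Poincar\'e lemma, its divided power de Rham complex resolves $\one$ by the induced modules $\OO(\mathfrak q^\sharp)\otimes\Lambda^j\mathfrak q^\vee$. Tensor with $X$ and take invariants. The same argument applies to $\mathfrak v^\sharp$.
\end{proof}

Let $Q\supset T$ be a parabolic subgroup with Lie algebra $\mathfrak q$, and let $\LL_Q$ be its preimage in $\LL$. Let $\mathcal A_Q\subset M_n(\Z_p)$ be the order of matrices which reduce into $\mathfrak q$, and put $\JJ_Q=(\mathcal A_Q\otimes W)^\times$. The inclusion of orders gives $\iota:\JJ_Q\to\LL_Q$. Define $\phi:\LL_Q\to\JJ_Q$ by applying $F$ to the entries in $\mathfrak q$, and by sending any other entry $V(x)$ to $p\otimes x$. The identities $FV=p$ and $V(x)y=V(xFy)$ show that $\phi$ is a homomorphism.

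\begin{lemma}\label{lem:parahoric}
The maps $\phi$ and $\iota$ are faithfully flat, with kernels $\mathfrak q^\sharp$ and $(\mathfrak{gl}_n/\mathfrak q)^\sharp$. Moreover:
\begin{enumerate}
\item If $\mu$ is a weight of $\phi_*X$, then $p\mu$ is a weight of $X\otimes\Lambda^*\mathfrak q^\vee$.
\item Every simple $\JJ_Q$-module has the form $\iota^*Y$, and $\iota_*\iota^*Y$ is built from the modules $\Lambda^j(\mathfrak{gl}_n/\mathfrak q)^\vee\otimes Y$.
\item For $Q\subset Q'$, induction from $\LL_Q$ to $\LL_{Q'}$ is $\RG(Q'/Q,-)$. In particular $\RG(\LL,X)=\RG(\LL_Q,X)$ for $X\in\DD(\LL)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is checked on entries, since $F$ is faithfully flat, $V$ is injective and $p=VF$. The kernel of $\iota$ is additive because $p$ kills $W[F]$. Parts (1) and (2) follow from Lemma~\ref{lem:pd}, as $\phi$ is the $p$th power map on $T$ and simple modules factor through the Levi quotient. Part (3) holds because $\LL_{Q'}/\LL_Q=Q'/Q$.
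\end{proof}

\begin{lemma}\label{lem:range}
Let $\PP$ be the space of hyperplanes in $D$, and let $Y$ be the homogeneous bundle attached to a representation whose weights have coordinates in $[a,b]$. Then the weights of $H^*(\PP,\Omega^j\otimes Y)$ have coordinates in $[a,b]$.
\end{lemma}

\begin{proof}
Consider weights for the $i$th factor of $T$. It fixes a point and a hyperplane of $\PP$. The complement of the hyperplane is an affine space whose coordinate functions have weight $-1$, so the sections over it have weights $\le b$. Along the hyperplane, $\Omega^j$ has weights $\le1$ and the normal bundle has weight $-1$. So the polar parts also have weights $\le b$. This gives the upper bound, and Serre duality gives the lower bound.
\end{proof}

\section{The stack of displays}\label{sec:displays}

Let $P$ be the stabilizer of the line $\omega=D_1$, and put $\HH=\LL_P$. For $1\le m\le n$ let $Q_m$ be the stabilizer of $D_{n-1},\ldots,D_{n-m+1}$. Thus $Q_1=GL_n$ and $Q_n$ is the Borel subgroup $B$. We also put $Q_{n+1}=B$.

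Define $\Pi\in M_n(\Z_p)$ by $\Pi e_1=pe_n$ and $\Pi e_i=e_{i-1}$ for $i>1$. Conjugation by $\Pi$ carries $\mathcal A_{P\cap Q_m}$ onto $\mathcal A_{Q_{m+1}}$. We put $\psi=\iota\circ\mathrm{Ad}(\Pi)$ and obtain faithfully flat maps
\[ \beta:\ \LL_{P\cap Q_m}\xrightarrow{\ \phi\ }\JJ_{P\cap Q_m}\xrightarrow{\ \psi\ }\LL_{Q_{m+1}}. \]
They are all restrictions of one homomorphism $\beta:\HH\to\LL$. Under $\psi$ the weight $\e_i$ corresponds to $\tau\e_i:=\e_{i-1}$, with indices mod $n$. We define
\[ \Y=[\LL/\HH],\qquad h\cdot U=hU\beta(h)^{-1}. \]
After taking inverse transposes and multiplying $U$ by a permutation matrix, this is the description by structure matrices of the stack of not necessarily nilpotent displays of height $n$ and dimension one \cite{Zink}.

A representation of $\HH$ defines a vector bundle on $\Y$, and $U$ is an isomorphism $\beta^*D\to D$. The bundle $\beta^*D$ has the Frobenius twist $(D/\omega)^{(p)}$ as a subbundle, with quotient $\omega^p$. We shall need the line bundle
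\[ \K=\det\bigl(\omega\otimes(D/\omega)^\vee\bigr),\qquad\text{of weight }\sum_{i\ge2}(\e_1-\e_i). \]

Put $\Y_1=\Y$ and $C^0=D$. Inductively, on $\Y_m$ we have $\omega\subset C^{m-1}$, and we put $C^m=U((C^{m-1}/\omega)^{(p)})$. Then $C^{m-1}/C^m\cong\omega^{p^m}$, so the map $\omega\to C^{m-1}/C^m$ is a section $v_m$ of $\omega^{p^m-1}$. Let $\Y_{m+1}$ be its zero locus, and put $\Y_m^\circ=\Y_m\setminus\Y_{m+1}$. A choice of bases adapted to the flag gives
\begin{equation}\label{eq:Ym}
\Y_m=[\LL_{Q_m}/\LL_{P\cap Q_m}].
\end{equation}
Here $v_m$ is the $(n-m+1,1)$ entry of $U^{-1}$ mod $V$. It is a nonzerodivisor for $m<n$ and a unit for $m=n$.

\begin{proposition}\label{prop:LT}
Let $R=(E_n)_0/p=\F_{p^n}[\![u_1,\ldots,u_{n-1}]\!]$. The formal completion of $\Y$ along $\Y_n$ is $[\mathrm{Spf}\,R/G_n]$, and $\Y_n=[\mathrm{Spec}\,\F_{p^n}/G_n]$. The bundle $\omega^t$ corresponds to $(E_n)_{2t}/p$. The bundle $D$ corresponds to the Dieudonn\'e module mod $p$ of the universal deformation, with Hodge filtration $\omega$ and Verschiebung $D\to D/C^1=\omega^p$.
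\end{proposition}

\begin{proof}
The operator $D^{(p)}\to(D/\omega)^{(p)}\to D$ is nilpotent on $\Y_n$. On $\Y_m^\circ$ with $m<n$ it is bijective on $C^m\ne0$. So the completion is the stack of nilpotent displays. Over any $\F_p$-algebra, nilpotent displays are equivalent to formal $p$-divisible groups, compatibly with Lie algebras and Dieudonn\'e crystals \cite{Zink,Lau}. By Lubin--Tate theory, those of height $n$ and dimension one form the stack $[\mathrm{Spf}\,R/G_n]$. Finally $\Y_n$ is reduced by \eqref{eq:Ym}.
\end{proof}

Next let $m<n$ and $r=n-m$. Replacing $\Pi$ by $\Pi^{(m)}\oplus1_r$ changes $\beta$ by conjugation with a permutation matrix, and does not change $\Y$. We make this replacement when we discuss $\Y_m^\circ$. Let $\LL^\circ$ be the group of block matrices $(U_{ij})_{i,j=1,2}$ with $U_{11}\in\LL_B^{(m)}$ and $U_{12}=0$, and put $\HH^\circ=\HH\cap\LL^\circ$. Inspection of the blocks shows that $\beta:\HH^\circ\to\LL^\circ$ is faithfully flat. The next lemma is the connected--\'etale sequence.

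\begin{lemma}\label{lem:slope}
$\Y_m^\circ=[\LL^\circ/\HH^\circ]$.
\end{lemma}

\begin{proof}
On $\Y_m^\circ$ we have $C^{m-1}=\omega\oplus C^m$. Choose bases in which $C^i$ is spanned by $e_1,\ldots,e_{m-i}$ and $e_{m+1},\ldots,e_n$. This gives $\Y_m^\circ=[\LL'/\HH\cap\LL']$, where $\LL'$ is defined like $\LL^\circ$ but with $U_{12}\equiv0$ mod $V$. Each element of $\HH\cap\LL'$ is uniquely of the form $h_xh$, with $h\in\HH^\circ$ and $h_x=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, $x\equiv0$ mod $V$. So it suffices to show that for each $U\in\LL'$ there is a unique $x$ with $h_x^{-1}U\beta(h_x)\in\LL^\circ$. This condition reads
\[ x=f(x):=(U_{11}\Pi^{(m)}Fx+U_{12})(U_{21}\Pi^{(m)}Fx+U_{22})^{-1}. \]
We have $V^jW\cdot VW\subset V^{j+1}W$. Hence $x\equiv x'$ mod $V^j$ implies
\[ f(x)-f(x')\equiv U_{11}\Pi^{(m)}F(x-x')U_{22}^{-1}\pmod{V^{j+1}}. \]
The matrix $U_{11}\Pi^{(m)}$ is strictly upper triangular mod $V$. So the $m$th iterate of $f$ is a contraction, and $f$ has a unique fixed point.
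\end{proof}

\section{Traces and the comparison of heights}\label{sec:traces}

Let $[\LL'/\HH']$ be one of the presentations in \eqref{eq:Ym} or Lemma~\ref{lem:slope}, or a product of such presentations. The functor $\beta_*$ preserves bounded finite-dimensional complexes. This follows from Lemma~\ref{lem:parahoric}; for $\HH^\circ$ see the proof of Proposition~\ref{prop:heights}. Fix $\V\in\DD(\HH')$. For $X,Y\in\DD(\LL')$ put
\[ \Phi Y=\beta_*(Y\otimes\V),\qquad \mathcal B(X,Y)=\RHom_{\HH'}(\beta^*X,Y\otimes\V)=\RHom(X,\Phi Y). \]
For a full subcategory $\C\subset\DD(\LL')$ let $\Tr(\C)=\int^{X\in\C}\mathcal B(X,X)$ be the coend over $\F_p$, that is, the Hochschild homology of $\C$ with coefficients in $\mathcal B$. Matrix coefficients give a map
\begin{equation}\label{eq:trace}
\Tr(\C)\longrightarrow\RG(\HH',\OO(\LL')\otimes\V)=\RG([\LL'/\HH'],\V).
\end{equation}
When $\beta=\psi\phi$ as above, we put $\Xi Y=\phi_*(Y\otimes\V)$, so that $\Phi=\psi_*\Xi$.

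\begin{proposition}\label{prop:trace}
Let $\C$ be a thick subcategory with $\Phi\C\subset\C$. Suppose that every object of $\DD(\LL')$ is carried into $\C$ by a power of $\Phi$.
\begin{enumerate}
\item The map \eqref{eq:trace} is an equivalence.
\item Suppose that there are a character $\chi$ and an object $X_0\in\C$ such that, for $Y\in\C$, the complex $\Xi Y$ is built from $\chi$ and $\RHom(\chi,\Xi Y)\simeq\RHom(X_0,Y)$ naturally in $Y$. Then $\Tr(\{X_0\})\to\Tr(\C)$ is an equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the map $\int^XX\boxtimes X^\vee\to\OO(\LL')$ in $\mathrm{Ind}\,\DD(\LL'\times\LL')$, where $X$ runs over $\DD(\LL')$. Simple $\LL'$-modules are absolutely simple, so the objects $Y\boxtimes Z^\vee$ generate. Maps from $Y\boxtimes Z^\vee$ to either side give $\RHom(Y,Z)$, by the Yoneda lemma and by Frobenius reciprocity. Hence the map is an equivalence. Restrict it to $\HH'$, tensor with $\V$ and take invariants. This proves (1) for $\C=\DD(\LL')$.

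If $\C'\subset\C''$ and $\Phi\C''\subset\C'$, then $\mathcal B(X,Y)=\int^{Z\in\C'}\RHom(X,Z)\otimes\mathcal B(Z,Y)$ for $X,Y\in\C''$. Exchanging the two coends gives $\Tr(\C'')=\Tr(\C')$. Apply this to the increasing and exhaustive sequence of subcategories $\Phi^{-i}\C$. This proves (1).

In (2) we have
\[ \mathcal B(X,Y)=\RHom(\psi^*X,\chi)\otimes_{\RHom(\chi,\chi)}\RHom(X_0,Y). \]
So $\mathcal B(X,-)$ is a colimit of shifts of $\RHom(X_0,-)$ on $\C$. It follows that $\mathcal B(X,Y)=\mathcal B(X,X_0)\otimes_{\RHom(X_0,X_0)}\RHom(X_0,Y)$, and we exchange coends again.
\end{proof}

For $m\ge1$ we put
\[ \mathcal M_m(t)=\RG\bigl(G_m,(E_m)_{2t}/(p,u_1^\infty,\ldots,u_{m-1}^\infty)\bigr). \]

\begin{proposition}\label{prop:heights}
For $1\le m\le n$ and every $t$, the cohomology of $\omega^t$ on $\Y\setminus\Y_{m+1}$ with supports in $\Y_m^\circ$ is
\[ \mathcal M_m(t)[1-m]\otimes\RG(GL_{n-m}(\Z_p),\F_p). \]
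There is an isomorphism of rings $H^*(\Y_1^\circ,\OO)\cong H^*(\Z_p^\times\times GL_{n-1}(\Z_p),\F_p)$.
\end{proposition}

\begin{proof}
For $m=n$ this follows from Proposition~\ref{prop:LT}. Let $m<n$ and $r=n-m$. By Lang's theorem, the quotient of $\LL^{(r)}$ by $F$-conjugation is $BGL_r(\Z_p)$. Block sum defines a map
\[ s:\Y^{(m)}\times BGL_r(\Z_p)\longrightarrow\Y\setminus\Y_{m+1} \]
which preserves $\omega$ and $v_1,\ldots,v_m$. It suffices to show that $s^*$ is an equivalence on cohomology with supports in the $m$th stratum. On both sides $v_1,\ldots,v_{m-1}$ is a regular sequence. So the local cohomology sheaves have compatible exhaustive filtrations whose quotients are powers of $\omega$ on the reduced strata. By Lemma~\ref{lem:slope} we are reduced to proving that
\[ \RG([\LL^\circ/\HH^\circ],\omega^a)\longrightarrow\RG([\LL^d/\LL^d],\omega^a),\qquad\LL^d=\LL_B^{(m)}\times\LL^{(r)}, \]
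is an equivalence for all $a$.

The kernel of $\beta$ on $\HH^\circ$ is the semidirect product of its kernel on $\LL_B^{(m)}$ with $\mathfrak q^\sharp$, where $\mathfrak q$ is spanned by the $E_{ij}$ with $i>m$ and $j\ge2$. The first factor commutes with the last $r$ factors of $T$. By Lemmas~\ref{lem:pd} and \ref{lem:parahoric}, $\Phi X$ is bounded and finite-dimensional. Moreover each of its weights $\mu$ satisfies
\[ |p\mu_i-\lambda_i|\le n-2\qquad(i>m) \]
for some weight $\lambda$ of $X$. The same holds for $\LL^d$. So on both sides Proposition~\ref{prop:trace}(1) applies to the category $\C$ of complexes whose weights have vanishing last $r$ coordinates.

These two categories are generated by the same characters. The centre of $GL_r$ acts with strictly negative weights on the higher cohomology of the lower left block of $\LL^\circ$ or $\HH^\circ$. Hence such a character has the same cohomology over $\LL^\circ$, $\HH^\circ$ and $\LL^d$. Restriction therefore identifies the two categories and the two bimodules $\mathcal B$, and so it identifies the traces. The last assertion is the case $m=1$, $a=0$.
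\end{proof}

\section{The cohomology group $H^*(\Y_n,\K^{-p})$}\label{sec:lie}

From here to the end of \S\ref{sec:ordinary} we assume $n\ge2$. Part (1) of the next proposition is due to Dotto and Le Hung \cite{DL}, and for large $p$ to Kang and Salch \cite{KangSalch}. We need more information for (2), so we prove both parts. The passage to the flag variety is taken from \cite{DL}.

\begin{proposition}\label{prop:lie}
\begin{enumerate}
\item $H^*(\Y_n,\OO)$ is an exterior algebra $\Lambda(x_1,x_3,\ldots,x_{2n-1})$, where $|x_i|=i$.
\item $H^*(\Y_n,\K^{-p})$ is a free $\Lambda(x_1,\ldots,x_{2n-3})$-module on two generators, of degrees $n-1$ and $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may extend scalars to $\overline\F_p$. This replaces $G_n$ by the stabilizer group $S_n$. Since $p>n+1$, the Sylow pro-$p$ subgroup of $S_n$ is $p$-saturated. There is a multiplicative, $\F_{p^n}^\times$-equivariant spectral sequence from $H^*(\mathfrak a_n)$ to its cohomology (\cite{Lazard,Sorensen}, \cite[\S6.3]{Ravenel}).

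The Lie algebra $\mathfrak a_n$ has a basis $e_{ij}$, indexed by the paths from $i$ to $j$ of length $1,\ldots,n$ in the oriented $n$-cycle. Its bracket is the commutator for concatenation, where longer paths are zero. The differentials of the spectral sequence lower the grading of cochains by length. The dual basis element $h_{ij}$ has weight $\e_j-\e_i$. The character group of $\F_{p^n}^\times$ is $\Z^n/(p-\sigma)\Z^n$, where $\sigma$ is a cyclic shift. On $\Y_n$ we have $\K=\bigotimes_{i=1}^{n-1}\omega^{1-p^i}$. So we need the part of $H^*(\mathfrak a_n)$ of weight congruent to $\chi$, where $\chi=0$ in (1), and $\chi=\pm\sum_{j\ne v}(\e_j-\e_v)$ for some vertex $v$ in (2).

Suppose that $\nu$ is a weight of $\Lambda^*\mathfrak a_n^\vee$ and $\nu-\chi=(p-\sigma)\mu$. The coordinates of $\nu-\chi$ are all $\le n$ or all $\ge-n$. As $n<p-1$, those of $\mu$ are all $\le0$ or all $\ge0$. But $\mu$ has degree $0$, so $\mu=0$. Thus only the weight $\chi$ itself contributes.

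Let $\mathcal R_n$ be the weight zero part of $H^*(\mathfrak a_n)$. Let $\mathfrak a_{n-1}\subset\mathfrak a_n$ be spanned by the $e_{ij}$ with $i,j\ne v$. We claim that $\mathcal R_n=\Lambda(x_1,\ldots,x_{2n-1})$, and that restriction to $\mathcal R_{n-1}$ is the quotient by $x_{2n-1}$. By symmetry we may take $v=1$.

We have $\mathfrak a_n=\mathfrak n\ltimes(\mathfrak{gl}_n/\mathfrak n)$, where $\mathfrak n$ is the nilradical of $\mathfrak b=\mathrm{Lie}\,B$. Hence $\mathcal R_n=H^*(\mathfrak n,\Lambda^*\mathfrak b)^T$, graded by total degree. This is equal to $H^*(B,\Lambda^*\mathfrak b)$. Indeed, filter by root subgroups. The cohomology of a root subgroup differs from that of its Lie algebra by classes whose weights are positive multiples of $-p\alpha$, where $\alpha$ is the root. These cannot contribute to weight zero, since no nonzero weight of $\Lambda^*\mathfrak n^\vee\otimes\Lambda^*\mathfrak b$ is divisible by $p$.

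The map from $\mathfrak b$ to the Borel subalgebra $\mathfrak b'$ of $D/\omega$ has kernel $D^\vee\otimes\omega$. So $\Lambda^*\mathfrak b$ is filtered by ideals, with quotients $\Lambda^jD^\vee\otimes\omega^j\otimes\Lambda^*\mathfrak b'$. Assume inductively that $H^*(P/B,\Lambda^*\mathfrak b')$ is $\mathcal R_{n-1}$ with trivial action. On $GL_n/P=\PP^{n-1}$ we have $\omega=\OO(-1)$. Hence only $j=0$ and $j=n$ contribute to $H^*(GL_n/B,\Lambda^*\mathfrak b)$, and they contribute trivial representations. Since $H^{>0}(GL_n,\one)=0$, this group is $\mathcal R_n$ with trivial action, and we obtain a long exact sequence of $\mathcal R_n$-modules
\[ \cdots\to\mathcal R_{n-1}[1-2n]\to\mathcal R_n\to\mathcal R_{n-1}\to\cdots. \]
The generators of $\mathcal R_{n-1}$ lift for degree reasons, and the claim follows. By Lazard \cite{Lazard}, $H^*(S_n,\mathbb Q_p)$ has dimension $2^n$. So the spectral sequence degenerates in weight zero, which proves (1).

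In (2) the $v$th coordinate of $\chi$ is $\pm(n-1)$. Every monomial of weight $\chi$ is therefore divisible by $\xi=\prod_{j\ne v}h_{vj}$, or in the other case by $\xi=\prod_{j\ne v}h_{jv}$. The remaining factors are $h_{vv}$ and generators dual to $\mathfrak a_{n-1}$. We have $d\xi=0$, and $\xi$ kills every term $h_{iv}h_{vj}$ with $i,j\ne v$, as well as $dh_{vv}$. Hence the cohomology in weight $\chi$ is
\[ \xi\cdot\mathcal R_{n-1}\otimes\Lambda(h_{vv}), \]
and $\mathcal R_n$ acts on it by restriction. By the claim it is free over $\Lambda(x_1,\ldots,x_{2n-3})$ on $\xi$ and $\xi h_{vv}$. The possible targets of differentials on these two classes are $\xi x_1$, $\xi h_{vv}$ and $\xi x_1h_{vv}$, and each has greater length than the source. So the spectral sequence degenerates.
\end{proof}

\section{The cohomology groups $H^*(\Y,\omega^{k(p-1)})$}\label{sec:weights}

We begin with $k=0$ and $k=1$. Put $A=\RG(\LL,\one)$. For $\W\in\DD(\HH)$ let
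\[ \EM(\W)=\RG(\HH,\W)\otimes_{A\otimes A}A, \]
where the two copies of $A$ act through the inclusion and through $\beta$. This is $\Tr(\{\one\})$ for the coefficient $\W$, so there are natural maps
\[ \EM(\W)\longrightarrow\RG(\Y,\W)\longrightarrow\RG(\Y_n,\W). \]
By Lemma~\ref{lem:parahoric}(3), $\EM(\W)$ is also $\Tr(\{\one\})$ for the presentation $\Y_n=[\LL_B/\LL_B]$, and the composite is the corresponding map \eqref{eq:trace}.

\begin{lemma}\label{lem:point}
The map $\EM(\W)\to\RG(\Y_n,\W)$ is an equivalence for $\W=\one$ and for $\W=\K^{-p}$.
\end{lemma}

\begin{proof}
Write $\W=\phi^*\chi$, where $\chi$ is the weight $0$ or $\sum_{i\ge2}(\e_i-\e_1)$ of $\JJ_B$. By Lemma~\ref{lem:parahoric}, applying $\Xi\psi_*$ to the character $\mu+\chi$ gives weights $\mu'+\chi$ with
\[ p\mu'=\tau\mu+\tau\chi+\nu, \]
where $\nu$ is a sum of distinct roots. So $p\deg\mu'=\deg\mu$, and $p\max\mu'\le\max\mu+n$. After finitely many steps the degree is $0$ and the maximum is $\le0$, so $\mu=0$. This condition then persists. Likewise $\Xi\one$ has only the weight $\chi$. Since $\RHom(\chi,\Xi Y)=\RG(\LL_B,Y)$, Proposition~\ref{prop:trace} applies with $X_0=\one$ to the category of those $Y$ for which $\Xi Y$ is built from $\chi$.
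\end{proof}

For the presentation $\Y=[\LL/\HH]$, Lemma~\ref{lem:parahoric}(1) says that the weights $\mu$ of $\phi_*X$ satisfy
\begin{equation}\label{eq:weights}
p\mu=\lambda+\sum_{i\in I}(\e_i-\e_1)+\nu.
\end{equation}
Here $\lambda$ is a weight of $X$, $I\subset\{2,\ldots,n\}$, and $\nu$ has degree $0$, with $\nu_1=0$ and $|\nu_i|\le n-2$.

\begin{lemma}\label{lem:orth}
We have $\phi_*((D/\omega)\otimes\omega^{-1})=0$, and the unit $A\to\RHom_\LL(D,D)$ is an equivalence. For $2\le a\le n-1$ we have $\RG(\LL,\Lambda^aD\otimes\Sym^aD^\vee)=0$.
\end{lemma}

\begin{proof}
Let $X=D/\omega$ with $a=1$, or $X=\Lambda^aD$ with $a\ge2$. Apply \eqref{eq:weights} to $X\otimes\omega^{-a}$. For $i\ge2$ we get $|p\mu_i|\le n$, so $\mu_i=0$. As $\mu$ has degree $0$, also $\mu_1=0$. Then $X$ has a weight with first coordinate $a+|I|$, which is false. So $\phi_*(X\otimes\omega^{-a})=0$. The other assertions follow, because $\omega^{-a}$ induces to $\Sym^aD^\vee$.
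\end{proof}

Put $\W_1=\beta^*D^\vee\otimes\omega^p$. The quotient map $\beta^*D\to\omega^p$ is an invariant vector $z\in\W_1$. On $\Y$ the maps $U$ and $D^\vee\to\omega^{-1}$ give a map $\W_1\to\omega^{p-1}$, which sends $z$ to $v_1$.

\begin{lemma}\label{lem:EM}
The maps $\EM(\one)\to\RG(\Y,\OO)$ and $\EM(\W_1)\to\RG(\Y,\omega^{p-1})$ are equivalences. The complex $\phi_*\one$ is built from $\one$.
\end{lemma}

\begin{proof}
Let $k\in\{0,1\}$ and $\V=\omega^{k(p-1)}$. Suppose that the weights of $X$ have coordinates in $[-c,k+c]$, where $c\ge0$. By \eqref{eq:weights}, the weights of $\Xi X$ satisfy
\[ -c-(n-1)\le p\mu_1\le pk+c,\qquad -c-(n-2)\le p\mu_i\le k+c+n-1\quad(i\ge2). \]
If $c\ge1$, their coordinates lie in $[1-c,k+c-1]$. If $c=0$, then also $p(\mu_1-k)=\lambda_1-k-|I|\ge-n$, and so $\mu=k\e_1$. In particular $\phi_*\one$ is built from $\one$.

By Lemma~\ref{lem:parahoric}, $\psi_*$ of a simple module is built from the complexes $\RG(\PP,\Omega^j\otimes Y)$, where $\PP=GL_n/Q_2$ and $Y$ is the corresponding $Q_2$-module. So $\psi_*$ preserves the range of coordinates, by Lemma~\ref{lem:range}. Moreover
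\[ \RHom(\omega^k,\Xi Y)=\RG(\HH,Y\otimes\omega^{-k})=\RHom_\LL(\Sym^kD,Y). \]
Thus Proposition~\ref{prop:trace} applies to the category of complexes with coordinates in $[0,k]$, with $\chi=\omega^k$ and $X_0=\Sym^kD$. This proves the lemma for $k=0$. For $k=1$, Lemma~\ref{lem:orth} identifies $\Tr(\{D\})$ with $\EM(\beta^*D^\vee\otimes D\otimes\omega^{p-1})$. It also shows that the inclusion $\omega\subset D$ identifies this complex with $\EM(\W_1)$.
\end{proof}

\begin{lemma}\label{lem:theta}
There is a map $\theta:\W_1\to\K^{-p}[n-1]$ in $\DD(\HH)$ which induces an equivalence on $\RG(\HH,-)$, and hence on $\EM$.
\end{lemma}

\begin{proof}
Identify representations of $Q_2$ with homogeneous bundles on $\PP$, so that $H^0(\PP,\OO(1))=D$. Then $\W_1=\beta^*(D^\vee(1))$ and $\K^{-p}=\beta^*\Omega^{n-1}$. By Serre duality there is an equivariant map $\theta_0:D^\vee(1)\to\Omega^{n-1}[n-1]$ which induces the evaluation $D^\vee\otimes D\to\one$ on $\RG(\PP,-)$. Put $\theta=\beta^*\theta_0$.

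Since $\phi_*\one$ is built from $\one$, the projection formula and Lemma~\ref{lem:parahoric}(2) show that $\RG(\HH,\beta^*Y)$ is built from the complexes $\RG(\LL,\RG(\PP,\Omega^j\otimes Y))$. So it suffices to show that $\theta_0$ induces an equivalence on each of these.

For $j=0$ the map is induced by evaluation. It is an equivalence by Lemma~\ref{lem:orth}, as $p\nmid n$. For $j\ge1$ the source vanishes, because $\RG(\PP,\Omega^j(1))=0$. For the target, tensor the Euler sequences
\[ 0\to\Omega^j\to\Lambda^jD(-j)\to\Omega^{j-1}\to0 \]
with $\Omega^{n-1}$. The middle term then has cohomology $\Lambda^jD\otimes\Sym^jD^\vee[1-n]$, since $j<p$. For $j=1$ it maps to the last term by evaluation, and for $j\ge2$ it is $\LL$-acyclic. By Lemma~\ref{lem:orth} and induction on $j$, the target vanishes for all $j\ge1$.
\end{proof}

By Lemmas~\ref{lem:point} and \ref{lem:EM}, restriction is an isomorphism $H^*(\Y,\OO)\cong H^*(\Y_n,\OO)$. We regard the $x_i$ as classes on $\Y$, and put $y=x_1x_3\cdots x_{2n-3}$.

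\begin{corollary}\label{cor:k=1}
The group $H^*(\Y,\omega^{p-1})$ has dimension $2^n$, and $H^1(\Y,\omega^{p-1})$ has dimension $2$. The class $yz$ has nonzero image in $H^*(\Y_n,\W_1)$.
\end{corollary}

\begin{proof}
The three preceding lemmas give
\[ \RG(\Y,\omega^{p-1})\simeq\EM(\W_1)\simeq\RG(\Y_n,\K^{-p})[n-1]. \]
The dimensions follow from Proposition~\ref{prop:lie}. The class $z$ is nonzero in $\EM(\W_1)$, since it maps to $v_1$. So $\theta(z)$ generates $H^{n-1}(\Y_n,\K^{-p})$, and $\theta(yz)=\pm y\,\theta(z)\ne0$ on $\Y_n$.
\end{proof}

The remaining weights are reached by multiplication with $v_1$.

\begin{proposition}\label{prop:Y2}
For $2\le k\le p-1$ we have $\RG(\Y_2,\omega^{k(p-1)})=0$.
\end{proposition}

\begin{proof}
We use \eqref{eq:Ym} with $m=2$ and $\V=\omega^{k(p-1)}$. By Proposition~\ref{prop:trace} with $\C=0$, it suffices to show that each object is killed by a power of $\Xi\psi_*$.

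Put $D'=D_{n-1}$ and $\ell=D/D'$. Let $\PP'=Q_2/Q_3$ be the space of hyperplanes in $D'$, and let $\phi'$ be the map $\phi$ for the stabilizer of $\omega$ in $GL(D')$. A simple $\JJ_{P\cap Q_2}$-module has the form $Y=\omega^{k+b}\otimes Y'\otimes\ell^c$, where $Y'$ is a simple $GL_{n-2}$-module.

The module $(\mathfrak{gl}_n/\mathfrak q_3)^\vee$ is an extension of $\Omega^1_{\PP'}$ by $D'\otimes\ell^{-1}$. So $\psi_*Y$ is built from modules $\ell^{k+b-i}\otimes\Lambda^iD'\otimes Z$, where $Z$ is a composition factor of some $H^*(\PP',\Omega^a\otimes Y'(c))$. Next apply $\Xi$, and take first the cohomology of the normal subgroup $\mathrm{Hom}(\ell,D')^\sharp$ of $\ker\phi$. We find that the weights of $\Xi\psi_*Y$ are among those of the complexes
\begin{equation}\label{eq:pieces}
\phi'_*\bigl(X'\otimes\omega^{k(p-1)}\bigr)\otimes\ell^{c'},\qquad X'=\Lambda^iD'\otimes\Lambda^jD'^\vee\otimes Z,
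\end{equation}
where $0\le i,j\le n-1$ and $pc'=k+b-i+j$. Write such a weight as $(k+b',\mu_2,\ldots,\mu_{n-1},c')$. By \eqref{eq:weights} for $GL(D')$,
\begin{equation}\label{eq:pieces2}
pb'=\lambda_1-k-|I|,\qquad |p\mu_a-\lambda_a|\le n-2,
\end{equation}
where $\lambda$ is a weight of $X'$ and $|I|\le n-2$.

Let $N$ be the largest absolute value among $b$, $c$ and the coordinates of the weights of $Y'$. By Lemma~\ref{lem:range} we have $|\lambda_a|\le N+1$. So the new value $N'$ satisfies
\[ pN'\le N+k+n-1\le N+2p-4. \]
Hence $N$ decreases until $N\le1$, and then stays there. Once $N\le1$, the formulas give $\mu_a=0$, $b'\le0$ and $c'\ge0$. Finally, $\deg Y-k$ is divided by $p$ at each step, so it is eventually $0$. After finitely many steps, therefore, only two simple modules occur:
\[ Y_0=\omega^k,\qquad Y_1=\omega^{k-1}\otimes\ell. \]

Start from $Y_c$, where $c\in\{0,1\}$ and $b=-c$. The coordinates of $Z$ lie in $[0,c]$. If $Y_0$ occurs in $\Xi\psi_*Y_c$, then \eqref{eq:pieces2} gives $k\le\lambda_1\le c+1$. So $c=1$ and $k=2$. If $Y_1$ occurs, then $p=k-c-i+j$. So $p-k\le n-1-c$, and in particular $k\ge3$.

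We claim that $Y_1$ does not occur for $c=1$. A complex \eqref{eq:pieces} with $c'=1$ has only the weight of $Y_1$, and it equals $Y_1\otimes\phi'_*(X'\otimes\omega^{p-k})$. So $\phi'_*(X'\otimes\omega^{p-k})$ has only trivial composition factors. Its derived invariants vanish, because $1\le p-k\le n-2$ and $\omega^{p-k}=\OO(k-p)$ is acyclic on $\PP^{n-2}$. Its lowest nonzero cohomology module would contain an invariant vector, so it is zero. This proves the claim.

Thus the only possible transitions are from $Y_1$ to $Y_0$ when $k=2$, and from $Y_0$ to $Y_1$ when $k\ge3$. In either case two further steps give zero.
\end{proof}

\section{Restriction to the ordinary stratum}\label{sec:ordinary}

In this section we show that $y$ survives on $\Y_1^\circ$. We do this on Lubin--Tate space, and write $\widehat H^*(\mathcal F)=H^*(G_n,\mathcal F\otimes R)$ for a bundle $\mathcal F$ on $\Y$. Let $\varphi$ be the Frobenius of the structure sheaf. On $H^*(\Y,\OO)\cong H^*(G_n,\F_{p^n})$ we have $\varphi^n=1$. In particular $y$ is in the image of $\varphi$.

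Over $R$ the bundle $D$ has the Gauss--Manin connection. Since the deformation is universal, the Kodaira--Spencer map
\begin{equation}\label{eq:KS}
\omega\otimes(D/\omega)^\vee\longrightarrow\Omega^1_R
\end{equation}
is a $G_n$-equivariant isomorphism.

\begin{lemma}\label{lem:jet}
The class $v_1y$ is nonzero in $\widehat H^*(\omega^{p-1})$.
\end{lemma}

\begin{proof}
Give $\W_1\cong D^\vee\otimes\omega^p$ the tensor product $\nabla$ of the Gauss--Manin connection and the canonical connection on the Frobenius pullback $\omega^p$. The kernel of $\W_1\to\omega^{p-1}$ is $(D/\omega)^\vee\otimes\omega^p$. By \eqref{eq:KS}, every section $f$ of $\omega^{p-1}$ has a unique lift $\delta f$ to $\W_1$ such that $\nabla\delta f$ maps to zero in $\omega^{p-1}\otimes\Omega^1_R$. The map $\delta$ is continuous, equivariant and linear over $p$th powers.

The section $z$ is the Verschiebung, which is horizontal. So $\delta v_1=z$. As $y$ is represented by a cocycle with values in $p$th powers, $\delta(yv_1)=yz$. This class is nonzero by Corollary~\ref{cor:k=1}.
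\end{proof}

\begin{lemma}\label{lem:periodic}
The class $v_1^jy$ is nonzero in $\widehat H^*(\omega^{j(p-1)})$ for every $j\ge1$. Hence $y$ has nonzero image in $H^*(\Y_1^\circ,\OO)$.
\end{lemma}

\begin{proof}
By \eqref{eq:KS} we have $\K\cong\Omega_R^{n-1}$. The determinant of $U$ trivializes $(\det D)^{p-1}$, so $\K^{p-1}\cong\omega^{n(p-1)}$. Twist the Cartier operator $\varphi_*\K\to\K$ by $\omega^{a(p-1)}\otimes\K^{-1}$. We obtain continuous equivariant maps
\[ u_a:\omega^{(pa-n)(p-1)}\longrightarrow\omega^{a(p-1)},\qquad u_a(f^pg)=f\,u_a(g)\quad(f\in R). \]

We claim that $u_a(v_1^{pa-n})=\pm v_1^a$. This may be checked over a separable closure of the fraction field of $R$. There the $p$-divisible group is an extension of $(\mathbb Q_p/\Z_p)^{n-1}$ by $\mu_{p^\infty}$. This gives a generator $w$ of $\omega$ with $v_1=w^{p-1}$, and a basis of $C^1\cong D/\omega$ fixed by $U$. By Serre--Tate theory \cite{Katz,Deligne}, the map \eqref{eq:KS} sends the resulting basis to logarithmic forms $dq_i/q_i$. Their product $\eta$ is fixed by the Cartier operator, and $\eta^{p-1}$ corresponds to $\pm w^{n(p-1)}=\pm v_1^n$. So $v_1^{pa-n}=\pm\eta\,(\eta^{-1}v_1^a)^p$, and the claim follows.

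Suppose that $v_1^j\varphi(y')=0$ for some $y'\in H^*(\Y,\OO)$. Put $a=\lceil(j+n)/p\rceil$. Multiplying by $v_1^{pa-n-j}$ and applying $u_a$, we get $v_1^ay'=0$. Since $p\ge n+2$, we have $a<j$ if $j\ge2$, and $a=1$ if $j=1$. So $v_1^jy=0$ would imply $v_1\varphi^{-r}(y)=0$ for all large $r$. Taking $r$ divisible by $n$ contradicts Lemma~\ref{lem:jet}.

The last assertion holds because $H^*(\Y_1^\circ,\OO)$ is the colimit of the groups $H^*(\Y,\omega^{j(p-1)})$ under multiplication by $v_1$.
\end{proof}

\begin{theorem}[Theorem B]\label{thm:B}
Let $n\ge2$ and $p>n+1$. Then $\mathcal M_n(k(p-1))=0$ for $1\le k\le p-1$. Consequently
\[ H^*\bigl(G_n;(E_n)_t/(p^\infty,u_1^\infty,\ldots,u_{n-1}^\infty)\bigr)=0\qquad\text{for }0<t<2p(p-1). \]
\end{theorem}

\begin{proof}
We use induction on $n$. By Proposition~\ref{prop:heights} and the inductive hypothesis, the strata $\Y_m^\circ$ with $2\le m<n$ contribute nothing in these weights. So there are exact triangles
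\begin{equation}\label{eq:triangle}
\mathcal M_n(k(p-1))[1-n]\longrightarrow\RG(\Y,\omega^{k(p-1)})\xrightarrow{\ \rho_k\ }\RG(\Y_1^\circ,\OO),
\end{equation}
where we trivialize $\omega^{p-1}$ on $\Y_1^\circ$ by $v_1$. By Proposition~\ref{prop:Y2}, it suffices to show that $\rho_1$ is an equivalence.

By Proposition~\ref{prop:heights} and \cite[Theorem 1.1]{DL}, the ring $\Lambda=H^*(\Y_1^\circ,\OO)$ is exterior on generators of degrees $1,1,3,5,\ldots,2n-3$. It has dimension $2^n$. By Corollary~\ref{cor:k=1}, it suffices to show that $\rho_1$ is surjective on cohomology.

The first term of \eqref{eq:triangle} has no $H^1$ when $k=1$. This is clear for $n\ge3$. For $n=2$ the group in question is the part of degree $2(p-1)$ of $H^0M_1^1$, which vanishes by \cite[Theorem 5.3]{MRW}. So $\rho_1$ is injective on $H^1$. Both sides have dimension $2$ there, so it is bijective.

Let $\bar x_i$ be the image of $x_i$ in $\Lambda$. By Lemma~\ref{lem:periodic},
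\begin{equation}\label{eq:nonzero}
\bar x_1\bar x_3\cdots\bar x_{2n-3}\ne0.
\end{equation}
Choose $h$ so that $\bar x_1,h$ is a basis of $\Lambda^1$. The image of $\rho_1$ contains $1$ and $h$, and is a module over the $\bar x_i$. So it contains the subalgebra generated by $h,\bar x_1,\ldots,\bar x_{2n-3}$.

If this subalgebra is not $\Lambda$, let $i\ge2$ be least such that $\bar x_{2i-1}$ is decomposable. Then $\bar x_{2i-1}=f+hg$, where $f$ and $g$ are polynomials in $\bar x_1,\ldots,\bar x_{2i-3}$ without constant term. It follows that $\bar x_1\bar x_3\cdots\bar x_{2i-1}=0$, which contradicts \eqref{eq:nonzero}. Thus $\rho_1$ is surjective.

For the last assertion, the central subgroup $\mu_{p-1}\subset G_n$ shows that the cohomology vanishes unless $2p-2$ divides $t$. In the remaining degrees it is $p$-power torsion, and multiplication by $p$ is bijective by the first assertion.
\end{proof}

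\section{Comparison of $L_nS$ and $S$}\label{sec:main}

Put $\Ext_n^{s,t}=\Ext^{s,t}_{E(n)_*E(n)}(E(n)_*,E(n)_*)$. By the change of rings theorem \cite{HS}, the chromatic resolution \cite{MRW} gives a spectral sequence
\[ H^s\bigl(G_m;(E_m)_t/(p^\infty,u_1^\infty,\ldots,u_{m-1}^\infty)\bigr)\Longrightarrow\Ext_n^{s+m,t},\qquad 0\le m\le n, \]
in which the term for $m=0$ is to be read as $\mathbb Q$ in bidegree $(0,0)$. Since $p>n+1$, the $m$th term vanishes for $s>m^2$. Hence $\Ext_n^{s,t}=0$ for $s>n^2+n$.

\begin{corollary}\label{cor:ext}
Let $n\ge1$, $p>n+1$ and $0<t<2p(p-1)$. Then $\Ext_n^{s,t}$ is $\Z/p$, generated by $\alpha_k$, if $(s,t)=(1,2k(p-1))$. It is zero otherwise.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:B} only $m=1$ contributes. In degree $t=2k(p-1)$ this term is $\Z/p$, concentrated in $s=0$ and generated by $v_1^k/p$.
\end{proof}

\begin{theorem}[Theorem A]\label{thm:A}
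Let $n\ge1$ and $p>n+1$.
\begin{enumerate}
\item Every invertible object of $\mathcal S_n$ is a suspension of $L_nS$, and $\Pic(\mathcal S_n)\cong\Z$.
\item The map $\pi_iS\to\pi_iL_nS$ is an isomorphism for $0\le i<2p(p-1)-n^2-n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $n\le p-2$, we have $n^2+n<2p(p-1)$.

(1) Let $X$ be invertible. By \cite[Theorem 2.4]{HS}, after a suspension there is an isomorphism of comodules $E(n)_*X\cong E(n)_*$. The $E(n)$-based Adams spectral sequence converges to $\pi_*X$ \cite[\S5]{HS}, and its $E_2$-term is $\Ext_n^{*,*}$. The differential $d_s$ on the class $1$ takes values in a subquotient of $\Ext_n^{s,s-1}$, where $s\ge2$. This group vanishes for $s>n^2+n$, and it vanishes for $2\le s\le n^2+n$ by Corollary~\ref{cor:ext}. So $1$ is represented by a map $S\to X$, which is an $E(n)$-equivalence. Thus $X\simeq L_nS$. Distinct suspensions are distinguished by rational homology.

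(2) A class in $\Ext_n^{s,t}$ with $t-s=i$ in the stated range has $0\le t<2p(p-1)$. So the only groups which contribute are $\Ext_n^{0,0}=\Z_{(p)}$ and those generated by the $\alpha_k$. These classes come from $\pi_*S$, and they are not hit because their filtration is at most $1$. Below the stem $2p(p-1)-2$, the groups $\pi_iS$ are generated by $1$ and by the elements $\alpha_k$ of order $p$ \cite{Ravenel}. The result follows.
\end{proof}

\begin{corollary}
Let $n\ge2$ and $p>n+1$. Then $\pi_iM_nS=0$ for $-n<i<2p(p-1)-n^2-n$.
\end{corollary}

\begin{proof}
The group $H^s(G_n;(E_n)_t/(p^\infty,\ldots,u_{n-1}^\infty))$ contributes to $\pi_{t-s-n}M_nS$, and $0\le s\le n^2$. In the stated range $0<t<2p(p-1)$, so Theorem~\ref{thm:B} applies.
\end{proof}

\begin{remark}\rm
The bound $t<2p(p-1)$ in Theorem~B is sharp for $n=2$, because of $\beta_1$. The hypothesis of Theorem~A(1) cannot be weakened to $p\ge n+1$, by the examples in \cite{HS,GHMR}. We do not determine $\Pic(\mathcal S_n)$ for $n\ge p-1$. In that range the group $G_{p-1}$, which has $p$-torsion, enters the chromatic resolution.
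\end{remark}

\end{document}
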